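\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dil}{\mathrm{dil}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Optimal couplings on subRiemannian Lie groups]{Partial regularity of optimal couplings on subRiemannian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a connected Lie group with a left-invariant subRiemannian distance and two smooth, compactly supported probability densities. We prove that their optimal coupling for the $L^2$-Wasserstein distance is induced by a $C^\infty$ diffeomorphism between open sets of full measure. Nothing is assumed about the step or the abnormal geodesics, and the mass may travel between points where the distance is not smooth.

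The proof rests on two further results. The first is an $\eps$-regularity theorem for time-dependent vector fields that satisfy H\"ormander's condition in space-time. The second confines all the transport geodesics issued near a typical one.

In the last section we obtain the same conclusion for the laws of two Brownian motions on an arbitrary Carnot group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{$L^2$ couplings}
This paper starts from two questions of Ambrosio and Rigot \cite[Section 7]{AR}. Having solved the quadratic transport problem on the Heisenberg group, they asked what happens on more general spaces, such as Carnot groups, and how regular the optimal map is. We first fix some notation and explain what this has to do with diffusions.

Let $G$ be a connected Lie group with a left Haar measure $dx$. Let $d$ be the left-invariant Carnot--Carath\'eodory distance attached to a Euclidean subspace $V$ that generates the Lie algebra $\g$. A coupling of two probability measures $\mu,\nu$ is \emph{optimal} if it achieves
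\[
\W_2(\mu,\nu)^2=\inf_{X\sim\mu,\ Y\sim\nu}\mathbb E\big[d(X,Y)^2\big].
\]
Write $\mu^a_t$ for the law at time $t$ of the horizontal Brownian motion issued from $a$. On the Heisenberg group, the results of H.-Q. Li \cite{Li} and Kuwada \cite{Ku} give $\W_2(\mu^a_t,\mu^{a'}_t)\le Cd(a,a')$. Bonnefont and Juillet \cite{BJ} showed that co-adapted couplings cannot achieve such a bound, and they built by hand a fixed-time coupling that achieves its $L^1$ analogue. In $L^2$ the natural fixed-time coupling is the optimal one. We describe its structure, on groups of any step.

\begin{theo}\label{thm:main}
Let $\mu=f\,dx$ and $\nu=g\,dx$ be probability measures on $G$ with $f,g\in C^\infty_c(G)$. There are an open set $U$ with $\mu(U)=1$ and a $C^\infty$ map $(t,x)\in[0,1]\times U\mapsto T_t(x)\in G$ such that:
\begin{enumerate}
\item[(i)] every $T_t$ is a diffeomorphism from $U$ onto an open set;
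\item[(ii)] $t\mapsto T_t(x)$ is the only minimising geodesic from $x$ to $T_1(x)$;
\item[(iii)] $(\mathrm{id},T_1)_\#\mu$ is the only optimal coupling of $\mu$ and $\nu$.
\end{enumerate}
\end{theo}

\begin{theo}\label{thm:brown}
If $G$ is a Carnot group, the same conclusion holds for $\mu=\mu^a_t$ and $\nu=\mu^{a'}_{t'}$, for all $a,a'\in G$ and $t,t'>0$.
\end{theo}

\begin{remark}
Thus the Jacobian equation $g(T_1)\,\mathrm{Jac}\,T_1=f$ holds classically on $U$, and every measure on the Wasserstein geodesic has a density which is smooth on an open set of full mass. The exceptional set cannot be removed, even in $\R^n$: take $\{f>0\}$ connected and the support of $g$ disconnected. Applied to free nilpotent groups, Theorem \ref{thm:brown} covers Brownian motion together with its iterated Stratonovich integrals up to any order.
\end{remark}

\subsection{Comparison with the Riemannian case}
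Optimal maps are smooth outside closed negligible sets in $\R^n$, by Figalli and Kim \cite{FK}, and on Riemannian manifolds, by De Philippis and Figalli \cite{DPF}. Variational proofs are due to Goldman and Otto \cite{GO} and to Otto, Prod'homme and Ried \cite{OPR}. These works need far less smoothness of the densities than we do. They use two facts: the potential is semiconvex, and the cost is smooth and non-degenerate near almost every transported pair.

In subRiemannian geometry the following was known.
\begin{itemize}
\item An optimal map exists when $d^2$ is locally Lipschitz in charts off the diagonal \cite{AR,AL,FR}, which includes step two, and for some rank-two structures in dimension four \cite{Ba}. In general step, existence is recorded as open in \cite{HZ}.
\item The map is approximately differentiable almost everywhere on the Heisenberg group \cite{FR}. When there are no non-trivial abnormal minimisers, it is differentiable at almost every point that it moves \cite{BR}. Absolute continuity of the interpolating measures is studied in \cite{FJ,FR}.
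\end{itemize}
Neither Riemannian fact is available on a general group. The cost is singular on the diagonal and at the endpoints of abnormal minimisers, and all the mass may move along such curves (translate along $\R$ in the product of the Heisenberg group with $\R$). Semiconcavity off the diagonal already fails in step two \cite{MM}, and the measure contraction property can fail in higher step \cite{BoR}.

\subsection{Two intermediate results}
Our proof never differentiates the distance. Seen from a moving point of a geodesic, the transport problem becomes a control problem with time-dependent vector fields, and we work with the latter.

Let $B_R$ be the Euclidean ball of radius $R$. A \emph{system} on a ball of $\R^n$ is a family $X=(X_1,\dots,X_m)$ of smooth vector fields depending smoothly on $t\in[0,1]$. We write $Z=(\partial_t,X_1,\dots,X_m)$. A function $w(t,x)=w_t(x)$ is \emph{$Z$-Lipschitz} if it is continuous and $Zw\in L^\infty$. It is a \emph{subsolution} if moreover
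\[
\partial_tw+\tfrac12|Xw|^2\le0\quad\text{almost everywhere.}
\]
A \emph{trajectory} solves $\dot y=\sum v_iX_i(t,y)$ on $[0,1]$, with $v\in L^2$. It is \emph{calibrated} if $w_t(y_t)-w_0(y_0)=\frac12\int_0^t|v|^2$ for every $t$.

\begin{theo}\label{thm:eps}
Let $X^j$ be systems on $\bar B_4$ converging in $C^\infty$ to a system for which $Z$ satisfies H\"ormander's condition on $[0,1]\times\bar B_4$. Let $w^j$ be subsolutions for $X^j$ tending uniformly to $0$. Let $\Pi^j$ be finite measures on calibrated trajectories. Assume that their initial and final marginals have densities $\rho^j_0,\rho^j_1$ on $B_3$, which converge in $C^\infty(\bar B_3)$ to the same positive constant.

Then for $j$ large there is a smooth family of embeddings $\Phi_t:B_2\to\R^n$, with $\Phi_0=\mathrm{id}$ and $|\Phi_t-\mathrm{id}|\le1/10$, such that every calibrated trajectory meeting $B_1$ is of the form $t\mapsto\Phi_t(x)$.
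\end{theo}

The second result is Proposition \ref{pro:conf}. It says that, along a sequence of scales, \emph{every} transport geodesic issued near a typical one stays near it for a while. An averaged statement would not be enough, since a geodesic that escapes may affect the potential only on a very thin set. With this in hand we blow up around a typical geodesic. The limit lives on a Carnot group that depends on the geodesic, and it reduces to an entire solution of $\det D^2\Psi=\mathrm{const}$. Such a solution is quadratic, and Theorem \ref{thm:eps} applies.

Several ideas are borrowed. Comparing an optimiser with its translates is the method of regularity by duality \cite{Br,GM}. Lemma \ref{lem:cacc} is a localised form of the monotonicity computation of Lasry and Lions \cite{LL}. Section \ref{sec:eps} combines harmonic approximation, in the spirit of \cite{GO}, with a Nash--Moser iteration \cite{Mo}. The comparison of two curves in Lemma \ref{lem:tile} is modelled on Crippa and De Lellis \cite{CDL}. De Giorgi's method was applied to Hamilton--Jacobi equations in \cite{CV}.

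\medskip
Section \ref{sec:prel} introduces calibrated curves and two estimates for H\"ormander systems. Theorem \ref{thm:eps} is proved in Section \ref{sec:eps} and the confinement in Section \ref{sec:conf}. Section \ref{sec:blow} contains the blow-up and the proof of Theorem \ref{thm:main}. The Brownian laws are treated in Section \ref{sec:gene}.

\section{Calibrated curves on a Lie group}\label{sec:prel}

\subsection{The group}
Let $n=\dim G$, and let $s\le n$ be such that the brackets of length at most $s$ of elements of $V$ span $\g$. We extend the Euclidean norm of $V$ to $\g$ and fix an orthonormal basis $\mathsf e_1,\dots,\mathsf e_m$ of $V$. The horizontal gradient $\nabla$ takes values in $V$.

Small elements of $\g$ are identified with elements of $G$ through the exponential. For them $ab$ is the group product and $da$ is Lebesgue measure. For $x$ in a bounded set, $d(x,ax)\le C|a|^{1/s}$ \cite{NSW}.

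A horizontal curve $\gamma:[0,1]\to G$ has a \emph{control} $u\in L^2([0,1],V)$, defined by $\dot\gamma=\gamma u$. Put
\[
A_\gamma(t)=\Ad_{\gamma_t}|_V:V\to\g,\qquad A_\gamma(t)^*:\g^*\to V.
\]
The curve $t\mapsto b_t\gamma_t$ has control $u+v$ if and only if
\begin{equation}\label{eq:b}
\dot b_t=b_t\,A_\gamma(t)v_t .
\end{equation}

\subsection{Potentials}\label{sub:pot}
There is a function $\varphi$ on $[0,1]\times G$, Lipschitz for $|t-t'|+d$, such that
\begin{equation}\label{eq:sub}
\varphi_{t'}(\gamma_{t'})-\varphi_t(\gamma_t)\le\frac12\int_t^{t'}|u|^2\qquad(t\le t')
\end{equation}
for all horizontal curves, and such that $\varphi_1(y)-\varphi_0(x)=d(x,y)^2/2$ on the support of every optimal coupling. Indeed, take a Kantorovich potential $\hat\varphi$ on $\operatorname{supp}\nu$ \cite[Theorem 5.10]{Vi} and a large constant $M$. Then
\[
\varphi_0(x)=\max\Big\{-M,\ \max_{y\in\operatorname{supp}\nu}\big(\hat\varphi(y)-d(x,y)^2/2\big)\Big\}
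\]
is bounded and Lipschitz, and the Hopf--Lax formula $\varphi_t(y)=\inf_x\{\varphi_0(x)+d(x,y)^2/2t\}$ gives $\varphi$.

The \emph{defect} of a curve is
\[
\Gamma(\gamma)=\tfrac12\|u\|_2^2+\varphi_0(\gamma_0)-\varphi_1(\gamma_1)\ge0,
\]
and $\gamma$ is \emph{calibrated} if $\Gamma(\gamma)=0$. Calibrated curves are minimising geodesics and give equality in \eqref{eq:sub}. Their speed is bounded, because $\varphi$ is Lipschitz. We lift one optimal coupling to a probability measure $\Pi$ on calibrated curves. By compactness, a calibrated curve starts from every point of $\{f>0\}$, and one ends at every point of $\{g>0\}$.

All curves below lie in a fixed bounded set. The setting is invariant under time reversal, which replaces $\varphi_t$ by $-\varphi_{1-t}$.

\subsection{Translating a calibrated curve}
For $u\in V$ set
\[
D(t,x,u)=\tfrac12|u|^2-\partial_t\varphi(t,x)-u\cdot\nabla\varphi(t,x).
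\]
By \eqref{eq:sub}, $\partial_t\varphi+\frac12|\nabla\varphi|^2\le0$ almost everywhere. Hence
\begin{equation}\label{eq:D}
\tfrac12|u-\nabla\varphi(t,x)|^2\le D(t,x,u)\le2D(t,x,u')+|u-u'|^2 .
\end{equation}
Mollifying $\varphi$ on the left, which commutes with $\nabla$, shows that $\frac d{dt}\varphi_t(a\gamma_t)=\frac12|u_t|^2-D(t,a\gamma_t,u_t)$ for almost all $(t,a)$. For small $R$ we define
\[
\bar D_\gamma(t,R)=\frac1{|B_R|}\int_{B_R}D(t,a\gamma_t,u_t)\,da,\qquad
E_\gamma(R)=\int_0^1\bar D_\gamma(t,R)\,dt .
\]
Thus $E_\gamma(R)$ is the mean of $\Gamma(a\gamma)$ over $a\in B_R$.

\begin{lemme}\label{lem:trans}
We have $\int E_\gamma(R)\,d\Pi(\gamma)\le CR^2$.
\end{lemme}

\begin{proof}
The function
\[
a\mapsto\int\Gamma(a\gamma)\,d\Pi=\mathrm{const}+\int\varphi_0(x)f(a^{-1}x)\,dx-\int\varphi_1(x)g(a^{-1}x)\,dx
\]
is smooth and non-negative, and it vanishes at the identity.
\end{proof}

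Let $\eta_\sigma$ be a standard mollifier supported in $B_\sigma$ and put $H_t(x)=\int\varphi_t(ax)\eta_\sigma(a)\,da$. The function $H$ also satisfies \eqref{eq:sub}, and its defect along $\gamma$ is at most $CE_\gamma(\sigma)$. Define $P(t,x)\in\g^*$ by
\[
P(t,x)\cdot\zeta=\frac d{dh}\Big|_{h=0}H_t(e^{h\zeta}x)=\int\varphi_t(ax)\eta^\zeta_\sigma(a)\,da .
\]
For $|\zeta|\le1$ the kernel $\eta_\sigma^\zeta$ has integral zero and is $O(\sigma^{-n-1})$, with differential $O(\sigma^{-n-2})$. In particular
\begin{equation}\label{eq:Psize}
|P|\le C\sigma^{1/s-1}.
\end{equation}

\begin{lemme}\label{lem:normal}
For every horizontal curve $\gamma$ and every $t_0\in[0,1]$,
\[
\|u-A_\gamma^*P(t_0,\gamma_{t_0})\|_2\le C\big(E_\gamma(\sigma)^{1/2}+\sigma^{-1}E_\gamma(\sigma)\big).
\]
For $\Pi$-almost every $\gamma$ there is $p\in\g^*$ with $u=A_\gamma^*p$, and $A_\gamma$ is real analytic.
\end{lemme}

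\begin{proof}
We have $\nabla H_t(\gamma_t)=A_\gamma(t)^*P(t,\gamma_t)$, and $|u_t-\nabla H_t(\gamma_t)|^2\le C\bar D_\gamma(t,\sigma)$ by \eqref{eq:D}. Moreover
\[
\frac d{dt}P(t,\gamma_t)\cdot\zeta=-\int D(t,a\gamma_t,u_t)\eta_\sigma^\zeta(a)\,da,
\]
so $P(t,\gamma_t)$ oscillates by at most $CE_\gamma(\sigma)/\sigma$. This proves the inequality.

By Lemma \ref{lem:trans} and Fatou's lemma, $\liminf_{\sigma\to0}\sigma^{-2}E_\gamma(\sigma)<\infty$ for almost every $\gamma$. Then $u$ lies in the finite-dimensional, hence closed, space $A_\gamma^*\g^*$. Finally, $\gamma$ solves the analytic equation $\dot\gamma=\gamma\,(\Ad_\gamma|_V)^*p$.
\end{proof}

Such a curve defines a moving frame. Let $Y_i(t)$ be the left-invariant field generated by $A_\gamma(t)\mathsf e_i$, acting on the variable $b$, and set
\begin{align*}
W(t,b)&=\varphi_t(b\gamma_t)-\varphi_t(\gamma_t)-p\cdot b,\\
\alpha_i(t,b)&=Y_i(p\cdot b)-u_i(t)=\tfrac12\,p\cdot[b,A_\gamma(t)\mathsf e_i]+O(|b|^2).
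\end{align*}
Then $W(t,0)=0$ and
\begin{equation}\label{eq:W}
\partial_tW=-D(t,b\gamma_t,u_t),\qquad YW+\alpha=\nabla\varphi_t(b\gamma_t)-u_t .
\end{equation}
In particular $\partial_tW+\frac12|YW+\alpha|^2\le0$. Along a calibrated curve $b\gamma$ with control $u+v$,
\begin{equation}\label{eq:Wcal}
\frac d{dt}W(t,b_t)=\tfrac12|v|^2-\alpha\cdot v .
\end{equation}

\subsection{Two estimates for H\"ormander systems}
A family of systems on a ball $\Omega$ is \emph{uniformly H\"ormander} if two conditions hold. First, for some $k$, at every point $n+1$ brackets of length at most $k$ of the fields $Z$ have a determinant bounded away from zero. Second, the coefficients are bounded in $C^{k'}$, for a large enough $k'=k'(k,n)$.

The constants below are uniform over such a family. We fix a smaller concentric ball $\Omega'$ and a compact interval $I\subset(0,1)$. The first lemma goes back to H\"ormander \cite{Ho}; we recall the proof to show the uniformity.

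\begin{lemme}\label{lem:horm}
If $w$ is $Z$-Lipschitz and $z\in\R^{1+n}$ is small, then
\[
\|w(\cdot+z)-w\|_{L^1(I\times\Omega')}\le C|z|^{1/k}\|Zw\|_1 .
\]
Consequently $\inf_c\|w-c\|_{L^1(I\times\Omega')}\le C\|Zw\|_1$. Moreover there is $q>1$ such that $\|w\|_q\le C(\|w\|_1+\|Zw\|_1)$ whenever $w$ is supported in $I\times\Omega'$.
\end{lemme}

\begin{proof}
To a bracket of length $l$ corresponds a composition of boundedly many flows of the fields $Z$, run for times $\pm|h|^{1/l}$. This composition is $C^1$ in $h$ and in the point, and its $h$-derivative at $h=0$ is the bracket \cite[Lemma 2.21]{NSW}. Locally, compose $n+1$ such maps for independent brackets. We obtain $\mathcal E_h$, $h\in\R^{1+n}$, such that $h\mapsto\mathcal E_h(x)$ is a $C^1$ diffeomorphism near $0$, uniformly in $x$.

Integrating along the flows gives $\|w\circ\mathcal E_h-w\|_1\le C|h|^{1/k}\|Zw\|_1$. Averaging over $|h|\le C\sigma$ proves the first bound on average over $|z|\le\sigma$, and the triangle inequality removes the average. The second bound follows by chaining balls of fixed size. The third is the Nikolskii--Besov embedding.
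\end{proof}

\begin{lemme}\label{lem:sup}
Let $w$ be $Z$-Lipschitz with $\partial_tw\le0$ and $|Xw|\le1-\partial_tw$, for instance a subsolution. Let $\Omega_1\subset\Omega_2\subset\Omega'$ be concentric balls whose radii differ by $\theta\le1$. Then, for a constant $M$,
\[
\min\Big(1,\sup_{I\times\Omega_1}|w|\Big)\le C\theta^{-M}\|w\|_{L^1([0,1]\times\Omega_2)}^{1/M}.
\]
Moreover the oscillation of $w$ on $I\times\Omega'$ tends to $0$ with $\|Zw\|_1$.
\end{lemme}

\begin{proof}
Truncation preserves the hypotheses, so assume $|w|\le1$. For $l\ge1$, the function $F=|w|^lw$ satisfies $\partial_tF\le0$ and $|XF|\le(l+1)|w|^l-\partial_tF$. For a cut-off $\chi$, an integration by parts in $t$ gives
\[
\|Z(\chi F)\|_1\le C\big(l+\|d\chi\|_\infty\big)\int_{\operatorname{supp}\chi}|w|^l .
\]
Put $l_0=1$ and $l_{j+1}=q(l_j+1)$. Let $J_j=\int|w|^{l_j}$, taken over cylinders that shrink geometrically from $I'\times\Omega_2$ to $I\times\Omega_1$, where $I'\subset(0,1)$ is a slightly larger compact interval. Lemma \ref{lem:horm} gives $J_{j+1}\le(C^{j+1}\theta^{-1}J_j)^q$. Hence $J_j^{1/q^j}\le C\theta^{-q/(q-1)}J_0$. Since $l_j/q^j$ has a finite positive limit, the first claim follows.

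For the second claim, apply the same argument to $w-c$, with $c$ given by Lemma \ref{lem:horm} on a slightly larger cylinder.
\end{proof}

\section{The $\eps$-regularity theorem}\label{sec:eps}

\subsection{Changing the frame}\label{sub:frame}
Suppose $\partial_tw+\frac12|Xw+\alpha|^2\le0$, where $\alpha$ is smooth. Let $S$ be a smooth solution of the corresponding equation, and $\Phi_t$ the flow of $\sum(X_iS+\alpha_i)X_i$. Expanding the square shows that $(w-S)(t,\Phi_t(x))$ is a subsolution for the system $\Phi_t^*X$. A trajectory along which $dw/dt=\frac12|v|^2-\alpha\cdot v$ becomes a calibrated trajectory, with control $v-XS-\alpha$. In this section $\alpha=0$.

We drop the index $j$ in Theorem \ref{thm:eps}; no constant will depend on it. Extend $X$, $\rho_0$ and $\rho_1$ to a flat torus containing $B_4$, with uniform bounds on all derivatives and with the densities bounded below.

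Fix $n_0\ge4$ large, and then $\eta>0$ small. Call a smooth function $\psi$ on the torus \emph{admissible} if $\|\psi\|_{C^{n_0}}\le\eta$. The method of characteristics then gives a solution $S$ with $S_0=\psi$, whose flow satisfies $|\Phi_t-\mathrm{id}|\le1/10$. Set
\[
w^\psi=(w-S)\circ\Phi,\quad X^\psi=\Phi_t^*X,\quad\rho^\psi dx=\Phi_1^*(\rho_1dx),\quad F^\psi=\rho^\psi-\rho_0 .
\]
Note that $w^\psi_0=w_0-\psi$. For $j$ large, the systems $X^\psi$ are uniformly H\"ormander on $B_3$, with some bracket length $k$.

The values of $X^\psi$ and $F^\psi$ at $x$ are smooth functions of the $2$-jet of $\psi$ at $x$. In the frame of $\psi$, the time-one map attached to $\psi+h$ is $x+\sum_i\int_0^1(X^\psi_ih)X^\psi_i\,dt$, to first order in $h$. Therefore, if $\psi+h$ is also admissible,
\begin{equation}\label{eq:lin}
\|F^{\psi+h}-F^\psi-\LL h\|_\infty\le C\|h\|_{C^2}^2,\qquad\LL=-\sum_i\int_0^1\mathsf X_i^*\mathsf X_i\,dt,\quad\mathsf X_i=\sqrt{\rho^\psi}\,X_i^\psi .
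\end{equation}

Below, $\Lambda$ is a large parameter, $\kappa=1/(14k)$ and $\theta=\Lambda^{-\kappa}$. We write $\|\cdot\|_{B_r}$ for the norm of $L^2(B_r)$.

\begin{lemme}\label{lem:cacc}
Let $\psi$ be admissible, with $|w^\psi|\le2/\Lambda$ on $[0,1]\times B_r$, where $1\le r\le2$. Let $\chi$ be a cut-off equal to $1$ on $B_{r-2\theta}$ and supported in $B_{r-\theta}$, with $|d\chi|\le C/\theta$. Then $\|w_t^\psi\|_{B_{r-\theta}}\le C\|w_0^\psi\|_{B_r}$ for all $t$, and
\[
\int\chi^2(w^\psi_0-w^\psi_1)\rho^\psi-\int\chi^2w^\psi_0F^\psi\le C\theta^{-2}\|w^\psi_0\|_{B_r}^2 .
\]
\end{lemme}

\begin{proof}
We work in the frame of $\psi$ and omit the superscript. While it is in $B_r$, a calibrated trajectory spends energy at most $C/\Lambda$. So if it meets $B_{r-\theta}$, its diameter is at most $C\Lambda^{-1/2}<\theta$. Along such a trajectory
\begin{equation}\label{eq:sand}
w_0(y_0)\le w_t(y_t)\le w_1(y_1)\le w_0(y_1).
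\end{equation}
Hence the $\Pi$-integral of $w_t(y_t)^2$ over these trajectories is at most $C\|w_0\|^2_{B_r}$. Taking $t=1$ and using $w_1\le w_t\le w_0$ gives the first claim.

Now integrate
\[
\frac d{dt}(\chi^2w_t)(y_t)=\tfrac12\chi^2|v|^2+2\chi w\,v\cdot X\chi\ge-2w^2|X\chi|^2
\]
against $dt\,d\Pi$. The left side gives $\int\chi^2w_1\rho^\psi-\int\chi^2w_0\rho_0$, and the second claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eps}}
Say that $\psi$ has property $\mathcal P(\Lambda,N,R)$ if it is a trigonometric polynomial with frequencies at most $\Lambda$ and
\[
\|\psi\|_{C^{n_0}}\le\eta-\Lambda^{-1},\qquad\sup_{[0,1]\times B_R}|w^\psi|\le\Lambda^{-1},\qquad\|w^\psi_0\|_{B_R}+\|F^\psi\|_{B_R}\le\Lambda^{-N}.
\]

\begin{lemme}\label{lem:step}
There is $N_0$ such that every $N\ge N_0$ has a threshold $\Lambda(N)$ with the following property. Let $\Lambda\ge\Lambda(N)$ and $3/2\le R\le2$, and let $\psi$ satisfy $\mathcal P(\Lambda,N,R)$. Then there is $h$ with $\|h\|_2\le\Lambda^{-N}$ such that $\psi+h$ satisfies $\mathcal P(\Lambda',N+\kappa/2,R-20\theta)$, where
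\[
\Lambda'=\Lambda^{1+\delta}\ge2\Lambda,\qquad\delta=\kappa/(2N+\kappa).
\]
\end{lemme}

We prove this lemma at the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Fix $\Lambda_0\ge\max(\Lambda(N_0),1/\eta)$ with $\sum_{i\ge0}20(2^i\Lambda_0)^{-\kappa}\le1/2$. For $j$ large, $\psi=0$ satisfies $\mathcal P(\Lambda_0,N_0,2)$.

Apply Lemma \ref{lem:step} repeatedly. We keep the same exponent $N$ until $\Lambda$ exceeds $\Lambda(N+\kappa/2)$, and then replace it by $N+\kappa/2$. The $i$-th correction has frequencies at most $\Lambda_i^2$ and $L^2$ norm at most $\Lambda_i^{-N_i}$, where $\Lambda_i\ge2^i\Lambda_0$ and $N_i\to\infty$. The sum of the corrections therefore converges in $C^\infty$ to an admissible $\psi$, and $w^\psi=0$ on $[0,1]\times B_{3/2}$.

In the frame of this $\psi$, a calibrated trajectory meeting $B_{3/2}$ has zero energy and is constant. The flow of $\psi$ is the required family $\Phi_t$.
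\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Put $\eps=\Lambda^{-N}$ and omit the superscript $\psi$. Constants may depend on $N$, and $\Lambda$ is large in terms of $N$. Let $\chi_1$ be a standard cut-off equal to $1$ on $B_{R-3\theta}$ and supported in $B_{R-2\theta}$. Let $Q_\Lambda$ be the projection on frequencies at most $\Lambda$.

\emph{Step 1: $w_0$ has few high frequencies.} By Lemma \ref{lem:cacc},
\[
\frac12\int_0^1\!\!\int_{B_{R-2\theta}}|Xw|^2\le\int_{B_{R-2\theta}}(w_0-w_1)\le C\theta^{-2}\eps^2 .
\]
So $\bar w=\chi_1w$ satisfies
\[
\|Z(\bar w|\bar w|)\|_1\le C\theta^{-2}\eps^2,\qquad\|\bar w_0-\bar w_t\|_2^2\le C\Lambda^{-1}\theta^{-2}\eps^2 .
\]
Apply Lemma \ref{lem:horm} to $\bar w|\bar w|$, and use $(a-b)^2\le2\big|a|a|-b|b|\big|$ and $\Lambda^{-1/k}=\theta^{14}$. We get $\|\bar w_0(\cdot+z)-\bar w_0\|_2\le C\theta^6\eps$ for $|z|\le1/\Lambda$. Averaging in $z$ and using Plancherel's formula,
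\begin{equation}\label{eq:high}
\|\bar w_0-Q_\Lambda\bar w_0\|_2\le C\theta^6\eps .
\end{equation}

\emph{Step 2: the correction.} Put $\bar F=\chi_1F$. As $\LL$ is symmetric and non-positive, there is a unique trigonometric polynomial $h$ with
\begin{equation}\label{eq:res}
h-\theta^4Q_{\Lambda'}(\bar F+\LL h)=Q_\Lambda\bar w_0,
\end{equation}
and $\|h\|_2\le\eps$. We claim that
\begin{equation}\label{eq:tail}
\|(1-Q_{\Lambda'})(\bar F+\LL h)\|_2\le\eps/\Lambda .
\end{equation}

Bernstein's inequality and the chain rule give $\|\mathsf X_i\|_{C^{J+1}}+\|\bar F\|_{C^J}\le C_J\Lambda^J$ for all $J\ge0$. Let $\bar\Lambda=\Lambda^{1+\delta/2}$ and, for an integer $l$ to be chosen,
\[
\tn{h}^2=\sum_{|\beta|\le l}\bar\Lambda^{-2|\beta|}\|\partial^\beta h\|_2^2 .
\]
Clearly $\tn{Q_\Lambda\bar w_0}\le C\eps$. Interpolation between $L^2$ and $H^J$, with $J\ge\max(l,2N/\delta)$, gives $\tn{\bar F}\le C\eps$.

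By Leibniz' rule, the commutators of $\bar\Lambda^{-|\beta|}\partial^\beta$ with $\mathsf X_i$ and with $\mathsf X_i^*$ are bounded from $\tn\cdot$ to $L^2$, uniformly in $\Lambda$. So, for the scalar product of $\tn\cdot$,
\[
\langle\mathsf X_i^*\mathsf X_ih,h\rangle\ge\tn{\mathsf X_ih}^2-C\tn{\mathsf X_ih}\,\tn h\ge-C\tn h^2 .
\]
Testing \eqref{eq:res} against $h$ gives $\tn h^2\le C\eps\tn h+C\theta^4\tn h^2$, so that $\tn h\le C\eps$. The left side of \eqref{eq:tail} is then at most
\[
C\Lambda'^{\,2-l}\|\bar F+\LL h\|_{H^{l-2}}\le C\eps\bar\Lambda^2\Lambda^{-\delta(l-2)/2}.
\]
This proves \eqref{eq:tail} if $l=l(N)$ is large.

Since $\Lambda'\le\Lambda^2$, we have $\|h\|_{C^{n_0}}\le C\Lambda^{2n_0+n}\eps$. For $N_0$ large this gives $\|h\|_{C^{n_0}}\le\Lambda^{-2}$ and $\|h\|_{C^2}^2\le\eps/\Lambda$. In particular $\|\psi+h\|_{C^{n_0}}\le\eta-1/\Lambda'$. Write $w',F'$ for the objects attached to $\psi+h$. As $S$ and $\Phi$ change by $O(\Lambda^{-2})$, we have $|w'|\le2/\Lambda$ on $[0,1]\times B_{R-\theta}$. Finally $w_0'=w_0-h$, so \eqref{eq:lin} and \eqref{eq:high}--\eqref{eq:tail} yield
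\begin{equation}\label{eq:e}
w_0'+\theta^4F'=e,\qquad\|e\|_{B_{R-3\theta}}\le C\theta^6\eps .
\end{equation}

\emph{Step 3: both terms in \eqref{eq:e} are small.} Apply Lemma \ref{lem:cacc} to $\psi+h$ with $r\le R-3\theta$. Drop the first integral, which is non-negative, and substitute \eqref{eq:e}. This gives
\[
\int\chi^2w_0'(w_0'-e)\le C\theta^2\|w_0'\|_{B_r}^2,\qquad\text{hence}\qquad\|w_0'\|_{B_{r-2\theta}}\le C\theta^6\eps+C\theta\|w_0'\|_{B_r}.
\]
Start from $\|w_0'\|_{B_R}\le2\eps$ and use this six times. We obtain $\|w_0'\|_{B_{R-15\theta}}\le C\theta^6\eps$, and then $\|F'\|_{B_{R-15\theta}}\le C\theta^2\eps$ by \eqref{eq:e}. The sum of these norms is at most $\theta\eps=\Lambda'^{-N-\kappa/2}$.

\emph{Step 4: the uniform bound.} By Lemmas \ref{lem:cacc} and \ref{lem:sup}, $|w'_{1/2}|\le C\theta^{-M}\eps^{1/M}$ on $B_{R-17\theta}$. This is at most $1/\Lambda'$ if $N_0$ is large. By monotonicity, $w'_1\le1/\Lambda'$ and $w'_0\ge-1/\Lambda'$ on that ball.

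Almost every point of $B_{R-18\theta}$ is the start of a calibrated trajectory of diameter less than $\theta$, and almost every point is the end of one. So \eqref{eq:sand} and continuity give $w_0'\le1/\Lambda'$ and $w_1'\ge-1/\Lambda'$ there. Since $w_1'\le w_t'\le w_0'$, the proof is complete.
\end{proof}

\section{Confinement of calibrated curves}\label{sec:conf}

\subsection{Tiles}
For a curve $\gamma$ and $\tau,R\in(0,1]$, the \emph{tile} $K=K_\gamma(\tau,R)\subset\g$ is the convex hull of the brackets of length $1,\dots,s$ of the vectors
\[
RA_\gamma(t)v,\qquad0\le t\le\tau,\quad|v|\le1 .
\]
It is symmetric, and $B_{cR^s}\subset K\subset B_{CR}$.

Brackets of length greater than $s$ of these vectors are $O(R^{s+1})$, and so are the remainders of order $s+1$ in the Campbell--Hausdorff series. For small $R$ they are absorbed in $K$. Thus for every $L$ and all small $R$,
\begin{equation}\label{eq:alg}
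a,b\in LK,\ \zeta\in K\quad\Longrightarrow\quad ab,\ [a,b],\ \Ad_a\zeta,\ \zeta(a)\in C_LK .
\end{equation}
Here $\zeta(a)$ is the value at $a$ of the left-invariant field $\zeta$, in the exponential chart.

Consequently there is $c_0>0$ such that, if $b$ solves \eqref{eq:b} with $b_0\in K$, and $t\le\tau$, then
\begin{equation}\label{eq:stay}
\ell:=R^{-1}\textstyle\int_0^t|v|\le c_0\quad\Longrightarrow\quad b_t-b_0\in C\ell K .
\end{equation}
If $b_0=0$ and $\int_0^\tau|v|\le c_0R$, it follows that $K_{b\gamma}\subset CK_\gamma$. Exchanging the two curves gives $K_\gamma\subset CK_{b\gamma}$.

Lemma \ref{lem:trans} controls averages over Euclidean balls. A tile may be much thinner than a ball, and its position depends on the curve. The next lemma transfers the control to tiles.

\begin{lemme}\label{lem:tile}
There are $\tau_*,R_*>0$ such that the following holds for $\tau\le\tau_*$, $R\le R_*$ and every finite measure $\lambda$ on $G$. For all $\gamma$ outside a set of $\Pi$-measure $C\tau^{1/4}$, the tile $K=K_\gamma(\tau,R)$ satisfies
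\begin{equation}\label{eq:typ}
\frac1{|K|}\int_K\int_0^\tau D(t,a\gamma_t,u_t)\,dt\,da\le\tau^{-1/2}R^2,\qquad\frac{\lambda(K\gamma_0)}{|K|}\le\tau^{-1/4}\lambda(G).
\end{equation}
\end{lemme}

\begin{proof}
Let $C_0\ge4$ be a constant, fixed below. Call $\gamma$ \emph{tame} if $E_\gamma(C_0R)\le\tau^{-1/4}R^2$. The other curves have measure at most $C\tau^{1/4}$.

Choose a maximal family of tame curves $\gamma^j$ with $\gamma_0^i\notin B_R\gamma_0^j$ for $i\ne j$. It has $O(R^{-n})$ elements, and the sets $B_{C_0R}\gamma^j_0$ have bounded overlap. Every tame curve can be written $\gamma_t=ab_t\gamma^j_t$ for some $j$, with $a\in B_R$ and $b_0=0$.

As long as $ab_t\in B_{2R}$, we have $B_R\gamma_t\subset B_{4R}\gamma_t^j$. Compare both controls with $\nabla\varphi_t$ on $B_R\gamma_t$. By \eqref{eq:D},
\[
|u_t-u^j_t|^2\le C\big(\bar D_\gamma(t,C_0R)+\bar D_{\gamma^j}(t,C_0R)\big).
\]
If $\tau_*$ is small, a continuity argument shows that $ab_t$ stays in $B_{2R}$ up to time $\tau$, and that
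\[
\int_0^\tau|u-u^j|^2\le C\tau^{-1/4}R^2,\qquad\int_0^\tau|u-u^j|\le C\tau^{3/8}R\le c_0R .
\]
Let $K_j$ be the tile of $\gamma^j$. Since $K=\Ad_aK_{b\gamma^j}$, the remarks preceding the lemma give
\[
|K|\ge c|K_j|,\qquad K\gamma_t\subset a(C_1K_j)\gamma^j_t\quad(t\le\tau).
\]
The constant $C_1$ does not depend on $C_0$, and we choose $C_0$ so that $B_R(C_1K_j)\subset B_{C_0R}$.

By \eqref{eq:D}, the left sides in \eqref{eq:typ} are bounded respectively by
\[
\frac C{|K_j|}\int_{C_1K_j}\Gamma(aa'\gamma^j)\,da'+C\tau^{-1/4}R^2\qquad\text{and}\qquad\frac C{|K_j|}\lambda\big(a(C_1K_j)\gamma_0^j\big).
\]
These bounds depend only on $j$ and $a$. By Fubini's theorem, their integrals over $a\in B_R$ are at most $C\tau^{-1/4}R^{n+2}$ and $C\lambda(B_{C_0R}\gamma_0^j)$. Now sum over $j$ and use that $f$ is bounded. The $\Pi$-integrals of the two left sides over tame curves are at most $C\tau^{-1/4}R^2$ and $C\lambda(G)$. Markov's inequality concludes the proof.
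\end{proof}

\subsection{The dilations of a geodesic}
Let $\gamma$ be as in the last part of Lemma \ref{lem:normal}, with $f(\gamma_0)g(\gamma_1)>0$. We write $A=A_\gamma$. From now on constants may depend on $\gamma$ and $p$. Put
\[
V_1=\operatorname{span}\bigcup_tA(t)V,\qquad V_{l+1}=V_l+[V_1,V_l],
\]
so that $V_s=\g$. Let $\dil_r$ act as $r$ on $V_1$, and as $r^l$ on a fixed complement of $V_{l-1}$ in $V_l$. From the definitions,
\[
\dil_rB_c\subset K_\gamma(1,r),\qquad K_\gamma(1,Lr)\subset\dil_rB_{C_L}.
\]

To a scale $r$ we attach $\sigma=r^{1+\iota}$, where $\iota=1/(n+3)$. A curve $\beta$ is \emph{good} if $E_\beta(\sigma)\le r^{-\iota/2}\sigma^2$, and \emph{bad} otherwise. The bad curves have measure $O(r^{\iota/2})$. For good curves,
\begin{equation}\label{eq:good}
E_\beta(\sigma)^{1/2}+\sigma^{-1}E_\beta(\sigma)=o(r).
\end{equation}

\begin{prop}\label{pro:conf}
For $\Pi$-almost every $\gamma$ there is a sequence $r\to0$ along which $E_\gamma(2\sigma)=O(\sigma^2)$ and the following holds. For every $L$ there are $C_L$ and $\tau_L\in(0,1)$ such that, for $r$ small:
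\begin{enumerate}
\item[(a)] $E_\gamma(Lr)\le C_Lr^2$;
\item[(b)] the bad curves starting in $(\dil_rB_L)\gamma_0$ have measure $o(\det\dil_r)$;
\item[(c)] $|W(0,\cdot)|\le C_Lr^2$ on $\dil_rB_L$, and the control $u+v$ of \emph{every} calibrated curve starting in $(\dil_rB_L)\gamma_0$ satisfies $\int_0^{\tau_L}|v|^2\le C_Lr^2$.
\end{enumerate}
The time-reversed versions of {\rm(b)} and {\rm(c)} hold as well.
\end{prop}

The proof uses the following lemma, which we prove afterwards.

\begin{lemme}\label{lem:short}
There is an integer $\Theta\ge2$ such that $K_\gamma(\tau/2,\Theta R)\supset2K_\gamma(\tau,R)$ for all $\tau,R$. There is also a function $\omega(\tau)$, tending to $0$ with $\tau$, with the following property. Suppose that $\tau,R$ are small and that the first bound in \eqref{eq:typ} holds. Then
\[
W(t,b')-W(0,b)\le\omega(\tau)R^2/\tau\qquad\text{for }b,b'\in\tfrac1{2n}K_\gamma(\tau,R),\ t\in[\tau/2,\tau].
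\]
\end{lemme}

\begin{proof}[Proof of Proposition \ref{pro:conf}]
\emph{Choice of the sequence.} Fix an integer $\Theta$ and put $\tau_i=2^{-i}$, $R_i=\Theta^ir$. Given a large $i_0$ and a scale $r$, we ask that $E_\gamma(2\sigma)\le2^{i_0/4}\sigma^2$. For all $i\ge i_0$ with $R_i\le R_*$, we also ask that $E_\gamma(R_i)\le\tau_i^{-1/4}R_i^2$ and that \eqref{eq:typ} holds at $(\tau_i,R_i)$, with $\lambda$ the initial marginal of the bad curves. We ask the same after time reversal.

These conditions fail on a set of measure at most $C2^{-i_0/4}$, uniformly in $r$. By Fatou's lemma, for almost every $\gamma$ and every $\Theta$, there is $i_0$ such that they hold along a sequence $r\to0$. We fix such a $\gamma$, and take $\Theta$ as in Lemma \ref{lem:short} for both directions of time. Property (a) follows at once.

Write $K_i=K_\gamma(\tau_i,R_i)$. Since $K_{i+1}\supset2K_i$, we have $\dil_rB_L\subset\frac1{4n}K_i$ for all $i\ge j$, where $j\ge i_0$ depends on $L$ but not on $r$. As $|K_j|\le C_L\det\dil_r$, the second bound in \eqref{eq:typ} gives (b).

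\emph{Proof of (c).} Let $b\gamma$ be calibrated, with $b_0\in\dil_rB_L$. By \eqref{eq:stay} there is $c_1>0$ such that, for $i\ge j$, the curve $b$ stays in $\frac1{2n}K_i$ as long as $t\le\tau_i$ and $\int_0^t|v|\le c_1R_i$. Suppose that this holds at some $t\ge\tau_i/2$. Since $|\alpha|\le CR_i$, identity \eqref{eq:Wcal} and Lemma \ref{lem:short} give
\begin{equation}\label{eq:energy}
\frac14\int_0^t|v|^2\le\big(\omega(\tau_i)+C\tau_i^2\big)R_i^2/\tau_i .
\end{equation}
After increasing $j$, the Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{eq:self}
t\in[\tau_i/2,\tau_i],\quad\int_0^t|v|\le c_1R_i\qquad\Longrightarrow\qquad\int_0^t|v|\le c_1R_i/\Theta .
\end{equation}

We claim that $\int_0^{\tau_i}|v|\le c_1R_i/\Theta$. Speeds are bounded, say $|v|\le C_2$. So the claim is true at the first index $i_1$ with $C_2\tau_{i_1}\le c_1R_{i_1}/\Theta$. As $r\to0$ we have $i_1\to\infty$ and $R_{i_1}=O(\tau_{i_1})\to0$, so all the radii involved are small.

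If the claim holds at $i+1$, with $j\le i<i_1$, then $\int_0^{\tau_i/2}|v|\le c_1R_i$. By \eqref{eq:self} and continuity in $t$, the claim holds at $i$. Descending to $i=j$, we obtain \eqref{eq:energy} with $t=\tau_j=:\tau_L$.

It remains to bound $W(0,b_0)$. Lemma \ref{lem:short} with $b'=0$ gives the lower bound. For the upper bound, take a calibrated curve starting at $b_0\gamma_0$. By \eqref{eq:Wcal}, $W(0,b_0)\le W(\tau_j,b_{\tau_j})+CR_j^2$, and Lemma \ref{lem:short} with $b=0$ applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:short}]
The matrix coefficients of $A$ span a finite-dimensional space of analytic functions. It has a basis $h_l(t)=t^{k_l}(1+O(t))$ with distinct exponents $k_l$. The functions $\tau^{-k_l}h_l(\tau\,\cdot)$ depend continuously on $\tau\in[0,1]$ in $C^\infty[0,1]$. They remain analytic and linearly independent at $\tau=0$, where they equal $t^{k_l}$.

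Write $\|h\|_\tau=\sup_{[0,\tau]}|h|$. By compactness, every $h$ in this space satisfies, for $0\le t\le\tau\le1$,
\begin{equation}\label{eq:bern}
\|h\|_\tau\le C\|h\|_{\tau/2},\qquad\tau^l|h^{(l)}(t)|\le C_l\|h\|_\tau,\qquad\|h\|_\tau\le C\sum_{l\le l_0}\tau^l|h^{(l)}(t)| .
\end{equation}
By duality these are inclusions between convex hulls. The first one gives $\Theta$.

By John's theorem there is a linear map $J:\R^n\to\g$ with $JB_1\subset K\subset JB_n$. Consider the system $X_i(t)=J^*(RY_i(\tau t))$ on $B_1$. The second bound in \eqref{eq:bern} gives $R\tau^lA^{(l)}(\tau t)\mathsf e_i\in C_lK$. By the argument for \eqref{eq:alg}, $\partial_t^lX_i$ is then a polynomial with bounded coefficients, up to a remainder which is $O(R)$ together with its derivatives. So $X$ is bounded in $C^\infty$.

By the third bound, $K$ lies in a fixed multiple of the convex hull of the brackets of length at most $s$ of the vectors $\pm R\tau^lA^{(l)}(\tau t)\mathsf e_i$, $l\le l_0$. This gives H\"ormander's condition uniformly at the origin. It holds uniformly on $B_1$ because left translations have Jacobian close to $1$. Thus the systems $X$ are uniformly H\"ormander.

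Put $w(t,y)=\tau R^{-2}W(\tau t,Jy)$. By \eqref{eq:W},
\[
\partial_tw=-\tau^2R^{-2}D,\qquad|Xw|\le\tau R^{-1}|\nabla\varphi-u|+C\tau .
\]
For small $\tau$, \eqref{eq:D} gives $|Xw|\le1-\partial_tw$, and \eqref{eq:typ} gives $\|Zw\|_1\le C\tau^{1/4}$. By Lemma \ref{lem:sup}, the oscillation of $w_{1/2}$ on $B_{1/2}$ is at most some $\omega(\tau)\to0$. Since $W$ is non-increasing in time,
\[
W(t,b')-W(0,b)\le W(\tau/2,b')-W(\tau/2,b)\le\omega(\tau)R^2/\tau .\qedhere
\]
\end{proof}

\section{The blow-up, a linear-quadratic transport problem}\label{sec:blow}

We fix $\gamma$ and a sequence $r\to0$ as in Proposition \ref{pro:conf}, and pass freely to subsequences. A curve near $\gamma$ is written $\beta_t=b_t\gamma_t$, with $b_t=\dil_ry_t$, and its control is now written $u+rv$. We denote by $\xi$ the $V_1$-component of $y$. Set
\[
Y^r=\dil_r^*(rY),\qquad\alpha^r=r^{-1}\alpha\circ\dil_r,\qquad W^r=r^{-2}W\circ\dil_r .
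\]

As $r\to0$, the rescaled product converges smoothly on compact sets, at rate $O(r)$, to the product $*$ of a Carnot group $G_0$ with first layer $V_1$ (see \cite{Be}). Likewise $Y^r_i$ converges to the left-invariant field $Y^0_i$ of $G_0$ generated by $A(t)\mathsf e_i$, and
\[
\alpha^r\cdot v\to\alpha^0\cdot v=\tfrac12\,p\cdot[\xi,Av].
\]
In particular, bounds on $y_0$ and $\|v\|_2$ give a bound on $y$, and then $\dot\xi=Av+O(r|v|)$. The fields $\partial_t,Y^0_i$ satisfy H\"ormander's condition, since by analyticity the derivatives of $A$ at any one time span $V_1$.

\subsection{The limiting trajectories}

\begin{lemme}\label{lem:mom}
We have $r|P|\to0$. After changing $p$ by a form that vanishes on $V_1$, the restriction of $P(t,(\dil_ry)\gamma_t)$ to $V_2$ converges to that of $p$, locally uniformly in $(t,y)$.
\end{lemme}

Such a change keeps $u=A^*p$ and modifies $W^r$ by a locally bounded function. So Proposition \ref{pro:conf} remains valid.

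\begin{proof}
The first claim follows from \eqref{eq:Psize}, since $\iota<1/s$.

For $|\zeta|\le1$ put $P^\zeta_t(b)=P(t,b\gamma_t)\cdot\zeta$. Suppose that $\overline{B_\sigma b}\subset B_\rho$ and $E_\gamma(\rho)\le C\rho^2$. Let $\Gamma_t\in[0,\Gamma]$ be the defect on $[0,t]$. Since $\eta_\sigma^\zeta$ has integral zero,
\begin{align*}
P_0^\zeta(b)-P_t^\zeta(b)&=\int\Gamma_t(ab\gamma)\,\eta^\zeta_\sigma(a)\,da,\\
Y(t)P^\zeta_t(b)&=\int\big(\nabla\varphi_t(ab\gamma_t)-u_t\big)\eta_\sigma^\zeta(a)\,da .
\end{align*}
Put $\Delta=(\rho/\sigma)^{n+2}$. The first expression is $O(\sigma\Delta)$. Its differential in $b$ is $O(\Delta)$, as one sees by letting the derivative fall on the kernel. The second expression is $O(\Delta)$ in $L^1(dt)$. Hence $\int_0^1|Y(t)P_0^\zeta(b)|\,dt=O(\Delta)$. Every $\xi\in V_1$ equals $\int_0^1Av\,dt$ for some $v$ with $\|v\|_\infty\le C|\xi|$. So the left-invariant derivative along $\xi$ satisfies
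\begin{equation}\label{eq:dP}
|\xi P_0^\zeta(b)|\le C\Delta|\xi| .
\end{equation}

By the ball--box theorem, every point of $\dil_rB_L$ is joined to $0$ by a curve of length $O(r)$ tangent to the left-invariant distribution $V_1$. Take $\rho=C_Lr$, which (a) allows. Then, on $\dil_rB_L$,
\[
|P(t,b\gamma_t)-P(0,\gamma_0)|=O(r^{1-\iota(n+2)})\to0 .
\]

Now take $b=0$ and $\rho=2\sigma$ in \eqref{eq:dP}. For $\xi,\zeta\in V_1$ we find that
\[
P(0,\gamma_0)\cdot[\zeta,\xi]=\xi P^\zeta_0(0)-\zeta P_0^\xi(0)
\]
is bounded. Moreover $P(0,\gamma_0)\to p$ on $V_1$, by Lemma \ref{lem:normal}. So $P(0,\gamma_0)$ converges on $V_2$ along a subsequence, and we redefine $p$ accordingly.
\end{proof}

A \emph{path} is a curve $\xi$ in $V_1$ with $\dot\xi=Av$ and $v\in L^2$. Its action is the quadratic form
\[
\A(\xi)=\frac12\int_0^1\big(|v|^2-p\cdot[\xi,Av]\big)\,dt .
\]
It is a \emph{Jacobi field} if $v=A^*(q+p\circ\ad_\xi)$ for a constant $q\in V_1^*$. This is Hamilton's equation for $\A$, with momentum $\varpi=q+\frac12\,p\circ\ad_\xi$. For a Jacobi field $\xi$ and any path $\xi'$, an integration by parts gives
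\begin{equation}\label{eq:var}
\A(\xi+\xi')=\A(\xi)+\varpi_1\cdot\xi'_1-\varpi_0\cdot\xi'_0+\A(\xi').
\end{equation}

Let $\beta$ be a good calibrated curve with $y_0\in B_L$, and put $q=r^{-1}(P(0,\beta_0)-p)|_{V_1}$. While $y$ is bounded, $A_\beta=\Ad_bA=A+r\,\ad_\xi A+O(r^2)$. So Lemma \ref{lem:normal}, \eqref{eq:good} and Lemma \ref{lem:mom} give
\begin{equation}\label{eq:jac}
v=A^*(q+p\circ\ad_\xi)+o(1)\quad\text{in }L^2,
\end{equation}
uniformly in $\beta$. By (c), $y$ and $\|v\|_2$ are bounded on $[0,\tau_L]$. The map $q\mapsto A^*q|_{[0,\tau_L]}$ is injective by analyticity, so $q$ is bounded. Gronwall's lemma and a continuity argument now show that $y$ and $\|v\|_2$ are bounded on $[0,1]$, and that \eqref{eq:jac} holds there. By time reversal, the same is true when $y_1\in B_L$.

Consider the image of $\Pi/\det\dil_r$, restricted to good curves, under $\beta\mapsto(y_0,q)$. Along a subsequence it converges vaguely to a measure $\Pi^0$. We regard $\Pi^0$ as a measure on trajectories of $Y^0$ whose projections $\xi$ are Jacobi fields. By (b) and the bounds just proved, no mass is lost. So the initial and final marginals of $\Pi^0$ are $m_0\,dy$ and $m_1\,dy$, with constants $m_0,m_1>0$.

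\subsection{The limit is affine}

\begin{lemme}\label{lem:cyc}
Let $\xi^1,\dots,\xi^l$ be Jacobi fields from the support of $\Pi^0$, and put $\xi^{l+1}=\xi^1$. If $\tilde\xi^j$ is a path from $\xi^j_0$ to $\xi_1^{j+1}$ for each $j$, then $\sum\A(\xi^j)\le\sum\A(\tilde\xi^j)$.
\end{lemme}

\begin{proof}
Approximate these trajectories by good curves $\beta^j=b^j\gamma$, with controls $u+rv^j$. Let $\tilde\beta^j=\tilde b^j\gamma$ start from $\beta_0^j$ with control $u+r\tilde v^j$. We choose $\tilde v^j$ within $o(1)$ of the control of $\tilde\xi^j$, in such a way that the $\xi$-components of $\tilde\beta^j_1$ and $\beta_1^{j+1}$ agree up to $O(r)$. Then
\[
\tilde b_1^j(b_1^{j+1})^{-1}=r^2\zeta+O(r^3),\qquad\text{with }\zeta\in V_2\text{ bounded.}
\]
Integrate $P$ along the corresponding one-parameter subgroup. By Lemma \ref{lem:mom},
\[
H_1(\tilde\beta^j_1)-H_1(\beta_1^{j+1})=p\cdot(\tilde b_1^j-b_1^{j+1})+o(r^2).
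\]
The function $H$ satisfies \eqref{eq:sub} along $\tilde\beta^j$, and its defect along $\beta^j$ is $o(r^2)$ by \eqref{eq:good}. Summing over $j$ gives
\[
\sum_j\Big(\tfrac12\|u+rv^j\|_2^2-p\cdot(b_1^j-b_0^j)\Big)\le\sum_j\Big(\tfrac12\|u+r\tilde v^j\|_2^2-p\cdot(\tilde b_1^j-b_0^j)\Big)+o(r^2).
\]
Each bracket has the form $\frac12\|u\|_2^2+r^2\int(\frac12|v|^2-\alpha^r\cdot v)$. Cancel the terms $\frac12\|u\|_2^2$, divide by $r^2$ and let $r\to0$.
\end{proof}

We use the J\"orgens--Calabi--Pogorelov theorem in the following form \cite{CL,Gu}: a convex function on $\R^l$ whose Monge--Amp\`ere measure is a positive multiple of Lebesgue measure is a quadratic polynomial.

\begin{prop}\label{pro:aff}
There is a polynomial $S_0(\xi)$ of degree at most two with the following properties. The characteristics of $\partial_tS+\frac12|Y^0S+\alpha^0|^2=0$ issued from $dS_0$ define diffeomorphisms $\Phi^0_t$ of $G_0$, for all $t\in[0,1]$. The measure $\Pi^0$ is carried by these characteristics.
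\end{prop}

\begin{proof}
\emph{The cost.} Lemma \ref{lem:cyc} with $l=1$ and \eqref{eq:var} show that $\A\ge0$ on paths vanishing at both ends. So every Jacobi field minimises $\A$ given its endpoints. Lemma \ref{lem:cyc} with $l=2$ shows that, for a dense set of pairs of endpoints, $\A$ is bounded below on the paths joining them.

Let $\xi$ be a Jacobi field vanishing at both ends. By \eqref{eq:var}, $\A(\xi)=0$ and
\[
\A(\xi'+h\xi)=\A(\xi')+h(\varpi_1\cdot\xi_1'-\varpi_0\cdot\xi_0')\qquad(h\in\R).
\]
Hence $\varpi_0=0$, and so $\xi=0$. Any two points are therefore joined by a unique Jacobi field. Its action is a quadratic form
\[
c(\xi_0,\xi_1)=c(\xi_0,0)+c(0,\xi_1)-\mathsf M\xi_1\cdot\xi_0,
\]
and $\varpi_0=-\partial_{\xi_0}c$. Since $(\xi_0,\varpi_0)$ determines $\xi_1$, the linear map $\mathsf M$ is invertible.

\emph{The map.} By Lemma \ref{lem:cyc} and Rockafellar's theorem, there is a convex function $\Psi$ on $V_1$ with $\mathsf M\xi_1\in\partial\Psi(\xi_0)$ on the support of $\Pi^0$. It is finite on a dense set, hence everywhere. So $\Pi^0$-almost surely the Jacobi field is a function of $\xi_0$, and $y_1=y_0*z(\xi_0)$ for a measurable map $z$.

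Right translations of $G_0$ send fibres of $y\mapsto\xi$ onto fibres, preserving their Lebesgue measure. Comparing the two marginals of $\Pi^0$ on product sets, we find that $d\Psi$ pushes Lebesgue measure to a positive multiple of Lebesgue measure. The slopes shared by two points form a null set, so the Monge--Amp\`ere measure of $\Psi$ is a positive multiple of Lebesgue measure. Thus $\Psi$ is a strictly convex quadratic polynomial. With $S_0=\Psi-c(\cdot,0)$ we have $\varpi_0=dS_0(\xi_0)$ on the support of $\Pi^0$. So $\Pi^0$ is carried by the characteristics.

\emph{No focusing.} The characteristic map has the form $\Phi^0_t(y)=y*z_t(\xi)$, and it covers an affine map $\xi_0\mapsto\xi_t$. It remains to see that this affine map is injective. Suppose that two of these Jacobi fields, $\xi$ and $\xi'$, meet at time $t$. Exchanging their tails gives
\[
c(\xi_0,\xi_1')+c(\xi_0',\xi_1)\le c(\xi_0,\xi_1)+c(\xi_0',\xi_1').
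\]
This reads $(d\Psi(\xi_0)-d\Psi(\xi_0'))\cdot(\xi_0-\xi_0')\le0$, so $\xi_0=\xi_0'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Consider the characteristic maps $\Phi^r_t$ of $\partial_tS+\frac12|Y^rS+\alpha^r|^2=0$ with initial datum $S_0$. They converge smoothly on compact sets to $\Phi_t^0$. On any given ball, and for $r$ small, they are therefore embeddings and define a smooth solution $S^r$. As in Subsection \ref{sub:frame}, put
\[
w^r=(W^r-S^r)\circ\Phi^r,\qquad X^r=(\Phi_t^r)^*Y^r .
\]
Then $w^r$ is a subsolution, and calibrated curves become calibrated trajectories. The systems $X^r$ converge smoothly. Their limit satisfies H\"ormander's condition, because the change of frame only adds a combination of the $Y^0_i$ to $\partial_t$. In the new frame both marginals of $\Pi/\det\dil_r$ have densities converging smoothly to $m_0$.

To apply Theorem \ref{thm:eps}, we must show that $w^r$ is uniformly close to a constant and that no calibrated curve escapes.

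\emph{Interior times.} Let $\chi\ge0$ be a test function, and integrate
\[
(\chi w_1^r)(y_1)-(\chi w_0^r)(y_0)
\]
against $\Pi/\det\dil_r$. By (c), $w^r_0$ and $w^r_1$ are locally bounded, so by (b) the bad curves contribute $o(1)$. By \eqref{eq:jac} and Proposition \ref{pro:aff}, the energy of the good curves in the new frame tends to $0$ in measure. So they also contribute $o(1)$.

Therefore $\int\chi(w_0^r-w_1^r)\to0$. Since $w^r$ is a subsolution, $Zw^r\to0$ locally in $L^1$. Subtract the constant $w^r_{1/2}(0)$ from $w^r$. By Lemma \ref{lem:sup}, $w^r\to0$ locally uniformly on $(0,1)\times\g$.

\emph{All times.} Take any calibrated trajectory starting in $B_L$. By (c) there is a fixed $\tau\in(0,1)$ such that it stays in a fixed ball up to time $\tau$. For $t\ge\tau$, as long as it stays in the doubled ball, its energy in the new frame is
\[
w_t^r(y_t)-w^r_0(y_0)\le w^r_\tau(y_t)-w_\tau^r(y_0)=o(1).
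\]
So its diameter on $[0,1]$ is $o(1)$, uniformly. Since $w^r_{1/2}(y_0)\le w^r_0(y_0)\le w^r_{1/2}(y_{1/2})$, we get $w_0^r\to0$ uniformly on $B_L$. Time reversal gives the same conclusions for trajectories ending in $B_L$ and for $w_1^r$. By monotonicity in time, $w^r\to0$ uniformly on $[0,1]\times B_4$.

\emph{Conclusion.} Theorem \ref{thm:eps} now applies to the curves that start or end in $B_3$. Fix one small $r$, and let $O$ be the neighbourhood of $\gamma_0$ corresponding to $B_{1/2}$. We obtain a smooth family of embeddings $T_t:O\to G$. The calibrated curves starting in $O$ are exactly the curves $t\mapsto T_t(x)$.

Let $U$ be the union of these neighbourhoods, over all $\gamma$ to which Proposition \ref{pro:conf} applies. Then $\mu(U)=1$. Exactly one calibrated curve starts from each point of $U$, so the local maps $T_t$ agree on overlaps.

Suppose $T_t(x)=T_t(x')$. Follow the curve from $x$ up to time $t$, and then the curve from $x'$. This concatenation is calibrated, so $T_1(x)=T_1(x')$. Theorem \ref{thm:eps} also shows that only one calibrated curve ends at each point of $T_1(O)$. Hence $x=x'$, which proves (i).

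Every minimising geodesic from $x$ to $T_1(x)$ is calibrated, which gives (ii). Every pair in the support of an optimal coupling is joined by a calibrated curve, which gives (iii).
\end{proof}

\section{Generalisation to the laws of Brownian motions}\label{sec:gene}

Let $G$ be a Carnot group, and write $\|x\|$ for the distance from $x$ to the identity. The densities $f,g$ in Theorem \ref{thm:brown} are smooth and bounded below by $C^{-1}e^{-C\|x\|^2}$. They and each of their left-invariant derivatives are $O(e^{-\|x\|^2/C})$ \cite[Chapter IV]{VSC}. The same upper bound holds for right-invariant derivatives, which are polynomial combinations of left-invariant ones.

\begin{proof}[Proof of Theorem \ref{thm:brown}]
Compactness of the supports was used for three things: to construct $\varphi$, to prove Lemma \ref{lem:trans}, and to keep the curves in a bounded set.

\emph{Growth of the displacement.} Let $\Sigma$ be a closed cyclically monotone set carrying all optimal couplings \cite[Theorem 5.10]{Vi}. Let $(x,y)\in\Sigma$ with $\ell=d(x,y)\ge4$, and let $z$ lie on a geodesic from $x$ to $y$, at distance $3$ from $x$. If $(x',y')\in\Sigma$ and $d(x',z)\le1$, then
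\[
\ell^2+d(x',y')^2\le d(x',y)^2+d(x,y')^2\le(\ell-2)^2+\big(d(x',y')+4\big)^2 .
\]
Hence $d(x',y')\ge\ell/2-3$. The unit ball around $z$ is thus sent into $\{\|y'\|\ge\ell/2-\|x\|-7\}$. Comparing masses with the Gaussian bounds gives $\ell\le C(1+\|x\|)$. Symmetrically, $\ell\le C(1+\|y\|)$. Both projections of $\Sigma$ are therefore closed, and so equal to $G$.

\emph{The potential.} Take conjugate potentials with $\varphi_1(y)-\varphi_0(x)\le d(x,y)^2/2$ and with equality on $\Sigma$. By the last paragraph they are finite, with local Lipschitz constants $O(1+\|x\|)$. So they grow at most quadratically, and the proof of Lemma \ref{lem:trans} applies.

Define $\varphi_t$ by the Hopf--Lax formula. If $d(x,z)\ge1$, let $y$ lie on a geodesic from $z$ to $x$, at distance $1$ from $z$. For $t\le1$,
\[
\varphi_0(x)+d(x,z)^2/2t\ge\varphi_1(y)+d(x,z)-\tfrac12 .
\]
For $z$ in a bounded set, the infimum defining $\varphi_t(z)$ may therefore be restricted to a bounded set. So $\varphi$ is locally Lipschitz. Calibrated curves with an endpoint in a bounded set then have bounded speed.

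\emph{Localisation.} Restrict $\Pi$ to the curves with an endpoint in a large open ball $\Omega$. These curves lie in a bounded set. The marginals of the restriction are at most $\mu$ and $\nu$, with equality on $\Omega$. Sections \ref{sec:conf} and \ref{sec:blow} use only an upper bound on the marginals, and their exact values near $\gamma_0$ and $\gamma_1$. They therefore apply to almost every curve with both endpoints in $\Omega$. Letting $\Omega$ increase to $G$ completes the proof.
\end{proof}

\end{document}
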